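\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\RG}{R\Gamma_c}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\DM}{DM}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\res}{res}

\begin{document}

\title{Finite-dimensional motives of Calabi--Yau fiber products}
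\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the fiber product of any two Beauville surfaces, in any relative position, has a finite-dimensional Chow motive. This gives three-parameter families of Calabi--Yau threefolds which satisfy the Kimura--O'Sullivan conjecture and whose very general members are not of abelian type. We apply the result to correspondences between rigid Calabi--Yau threefolds.
\end{abstract}
\maketitle

\section*{Introduction}
According to the Tate conjecture, two rigid Calabi--Yau threefolds over $\QQ$ with the same modular form are related by a correspondence. Fiber products of rational elliptic surfaces (see \cite{Schoen,Schuett,HV}) are a natural testing ground for this prediction, and many correspondences between them were constructed by Kapustka in \cite{Kap}. Such a correspondence is expected to identify not only the L-series but also the Chow groups of homologically trivial cycles. This would follow from the conjecture of Kimura and O'Sullivan that all Chow motives are finite-dimensional (see \cite{Kim}). That conjecture is known for motives of abelian type, i.e.\ those in the tensor category generated by curves, and hence for some Calabi--Yau varieties (see \cite{LV}). To our knowledge all the examples in the literature are of this type (cf.\ \cite[Remark 19]{Lat}). The motive of a Calabi--Yau threefold usually is not.

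In this paper we prove the conjecture for fiber products of Beauville surfaces, i.e.\ of semi-stable elliptic surfaces over $\PP^1$ with four singular fibers (see \cite{Beau}). Our main result, Theorem \ref{main}, says that \emph{every smooth projective threefold dominated by the fiber product of two Beauville surfaces has a finite-dimensional motive}. The same holds after base change to any double cover of $\PP^1$ branched away from the singular fibers. The relative position of the two surfaces is arbitrary. For a very general position the motive is not of abelian type. Special positions give rigid threefolds, among them the self-products of Schoen and the twisted products of Sch\"utt. For these any correspondence that is nonzero on the holomorphic forms does identify the Chow groups of homologically trivial cycles. We assume no conjecture.

The proof has three steps. The first produces algebraic cycles. The Picard--Fuchs equation of a Beauville surface is not rigid, but its solutions satisfy a multiplication formula due to Kontsevich (see \cite{Kon,KO,GMRS}). We realize this formula by a correspondence with a K3 surface and iterate it. In the second step we use these cycles to embed a high symmetric power of a quadratic twist of our motive into a motive that vanishes for elementary reasons. The geometry here is borrowed from the construction of automorphic sheaves by Drinfeld and Laumon (\cite{Dr,Lau}), from the vanishing conjecture of \cite{FGV}, and from the geometric Rankin--Selberg method of Lysenko (\cite{Lys}). Those works deal with $\ell$-adic sheaves, whereas we need relations modulo rational equivalence. In the last step we remove the twist by specialization.

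\section{Hecke modifications and Beauville surfaces.}
We work over $\CC$. Chow groups have rational coefficients, motives are contravariant, and $\LL$ is the Lefschetz motive. A Chow motive is \emph{finite-dimensional} if it is a sum $M^+\oplus M^-$ with $\Lambda^kM^+=\Sym^kM^-=0$ for some $k$. By \cite{Kim} this property holds for curves and is preserved by sums, tensor products and direct summands. Moreover, a homologically trivial endomorphism of a finite-dimensional motive is nilpotent.

\subsection{Motives over a base.}
Let $\DM(T)$ be the category of constructible Beilinson motives over $T$. We use its six operations, localization and continuity (\cite{CD1}), and its $\ell$-adic realization (\cite{CD2}). We write $\RG(T,P)$ for the direct image with compact support of $P\in\DM(T)$ to the point, and we often omit pull-backs from the notation. An object whose geometric fibers are zero is zero. Hence the vanishing of $\RG(T,P)$ follows from its vanishing on the strata of a stratification of $T$, or on the geometric fibers of a morphism from $T$.

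Let $T$ be smooth, irreducible and quasi-projective. We call $P$ \emph{pure} if it is a direct summand of $p_*\one$ with $p\colon Y\to T$ projective and $Y$ smooth over $\CC$. By \cite{Jin} we have
$$\Hom(p_*\one,p'_*\one)=\CH_{\dim Y'}(Y\times_TY'),$$
compatibly with restriction to open subsets. Taking closures of cycles, we see that a morphism between pure objects extends to $T$ from any open subset, and from the generic point.

We call $P$ \emph{admissible} if it is pure, its geometric fibers are finite-dimensional Chow motives, and its realization is a shift of the intermediate extension of a local system on a dense open subset. The next lemma is in the spirit of \cite{CH,Wil}.

\begin{lem}\label{spread}
Let $P$ be admissible.
\begin{enumerate}
\item An idempotent of $P$ over a dense open subset extends to an idempotent over $T$.
\item If $P'$ is pure and the generic fiber of $P$ is a direct summand of that of $P'$, then $P$ is a direct summand of $P'$.
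\end{enumerate}
\end{lem}
\begin{proof}
Let $g$ be an endomorphism of $P$ that vanishes at the generic point. Its realization is zero, since an endomorphism of an intermediate extension is determined generically. By Kimura's theorem $g$ is nilpotent on every fiber. By continuity and noetherian induction it is nilpotent on each stratum of a finite stratification. The localization triangles then show that $g$ is nilpotent.

For (1), extend the idempotent to an endomorphism $e$. As $e^2-e$ is nilpotent, a polynomial in $e$ is the required idempotent. For (2), extend the inclusion and the projection. Their composition is unipotent, hence invertible.
\end{proof}

Let $\kappa\in\DM(\Gm)$ be the anti-invariant part of the direct image of $\one$ by the squaring map. We write $\kappa(g)$ for its pull-back by an invertible function $g$. Multiplication by $-1$ acts trivially on the motive of $\Gm$, so
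\begin{equation}\label{kummer}
\RG(\Gm,\kappa)=0.
\end{equation}

\subsection{One Hecke modification.}
Let $S\to\PP^1$ be a Beauville surface, defined over a countable algebraically closed field $K_0\subset\CC$. Denote its fibers by $E_t$. Choose a coordinate $t$ in which the singular fibers lie over $\Sigma=\{s_1,s_2,s_3,\infty\}$, and put $f=\prod(t-s_i)$.

A \emph{parabolic sheaf} is a coherent sheaf $V$ of rank two on $\PP^1$, locally free along $\Sigma$, with a line in $V|_s$ for each $s\in\Sigma$. These form a smooth algebraic stack $\mathcal P$. The \emph{modification} of $V$ at $x\notin\Sigma$ along a line of $V|_x$ is the subsheaf of sections whose value at $x$ lies in that line. We denote by $V^\infty$ the modification at $\infty$ along the parabolic line, whose new line is the kernel of $V^\infty|_\infty\to V|_\infty$. This operation commutes with the other modifications, and $(V^\infty)^\infty=V(-\infty)$.

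We recall a rational function $z$ on $\mathcal P$ (cf.\ \cite{EFK,UdB}). Suppose that $V\simeq\OO(m)^2$ and that the four lines are distinct points of $\PP(\CC^2)$. Send the line over $\infty$ to infinity. The others become numbers $y_1,y_2,y_3$, defined up to an affine transformation. We define $z=z(V)$ by requiring $(y_i)$ to be affinely equivalent to $(1/(s_i-z))$. In odd degree we put $z(V)=z(V^\infty)$. Thus $z$ is unchanged by $V\mapsto V^\infty$ and by twisting with line bundles.

\begin{lem}\label{hecke}
Let $x,y$ be algebraically independent elements of a field $K\supset K_0$.
\begin{enumerate}
\item Let $V$ be defined over $K$ with $z(V)=y$. In a suitable coordinate $p$ on $\PP(V|_x)$, the value of $z$ on the modification of $V$ at $x$ is
$$h_{x,y}(p)=p-\frac{f(p)}{(p-x)(p-y)}.$$
\item Let $V=\OO\oplus\OO(2)$ with all four lines in $\OO$. Its modification at $x$ along a line different from both summands has $z=x$.
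\end{enumerate}
\end{lem}
\begin{proof}
(1) We may assume that $V=\OO^2$ and $y_i=1/(s_i-y)$. Let $V'$ be the modification along $(u:1)$. Then $V'^\infty(1)$ has the basis $(t-x,0)$, $(u,1)$, and the second vector spans the line at $\infty$. The new coordinates are $(s_i-x)/(y_i-u)$. For $u=1/(p-y)$ they are proportional to $(s_i-x)(s_i-y)/(s_i-p)$. Consider the polynomial
\begin{equation}\label{F}
F=(t-x)(t-y)(t-z)-f(t),
\end{equation}
which has degree two in $t$. For $z=h_{x,y}(p)$ it factors as $(t-p)(\alpha t+\beta)$. Evaluating at $s_i$ we get
$$\frac{(s_i-x)(s_i-y)}{s_i-p}=\alpha+\frac{\alpha z+\beta}{s_i-z},$$
as required.

(2) Up to a twist, the modification $V'$ is obtained by adjoining the local section $(1,1)/(t-x)$ to $V$. Then $V'^\infty(-1)$ has the basis $e_1=(1,1)/(t-x)$, $e_2=(0,1)$, and $e_2$ spans the line at $\infty$. At $s_i$ we have $(1,0)=(s_i-x)e_1-e_2$, so $y_i=-1/(s_i-x)$.
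\end{proof}

The map $h_{x,y}$ has degree two. It is branched at the zeros of the discriminant $\Delta(x,y,z)$ of \eqref{F}, and these do not lie in $\Sigma$. As $S$ is rational, its pull-back $Y_{x,y}$ by $h_{x,y}$ is a K3 surface.

\begin{lem}\label{k3}
There is a correspondence from $E_x\times E_y$ to $Y_{x,y}$, defined over $K_0(x,y)$, which is nonzero on holomorphic two-forms.
\end{lem}
\begin{proof}
The Hodge bundle of $S$ is $\OO(1)$. Let $\omega$ be its section vanishing at $\infty$. The Kodaira--Spencer map $\OO(2)\to\Omega^1(\log\Sigma)$ is an isomorphism, so the Picard--Fuchs equation of $\omega$ has no singularities outside $\Sigma$. Its exponents are $0,0$ at $s_i$ and $1,1$ at $\infty$. It is therefore $(\mathcal D_t+c)u=0$ for a constant $c$, where $\mathcal D_t=\partial_tf(t)\partial_t+t$.

A direct computation gives
$$(\mathcal D_x-\mathcal D_y)\frac1F=(x-y)\,\partial_t\left(\frac{t-z}{F}-\frac{(t-x)(t-y)(t-z)^2}{F^2}\right).$$
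Taking the residue at a root of $F$ and using the symmetry in $x,y,z$, we recover the identity of \cite{GMRS,KO}:
$$\mathcal D_x\Delta^{-1/2}=\mathcal D_y\Delta^{-1/2}=\mathcal D_z\Delta^{-1/2}.$$

Twist the local system $H^1(E_z,\QQ)$ by the character of the double cover $h_{x,y}$, and let $\mathbb T\subset H^2(Y_{x,y},\QQ)$ be its parabolic cohomology. The rank of the invariants drops by one at the four points of $\Sigma$ and by two at the two branch points. So $\mathbb T$ has rank $4+4-4=4$. It contains the holomorphic form $\Delta^{-1/2}\omega\wedge dz$, whose periods are integrals $\int\Delta^{-1/2}u(z)\,dz$ over closed twisted cycles. The operator $\mathcal D_z$ is formally self-adjoint, so these periods are killed by $\mathcal D_x+c$ and $\mathcal D_y+c$.

As $(x,y)$ varies we obtain a nonzero map from $\mathbb T^\vee_\CC$ to the local system $H^1(E_x,\CC)\otimes H^1(E_y,\CC)$. The latter is irreducible of rank four. Hence
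\begin{equation}\label{T}
\mathbb T\simeq H^1(E_x,\QQ)\otimes H^1(E_y,\QQ)
\end{equation}
as local systems. This isomorphism is unique up to a scalar. By the theorem of the fixed part it respects the Hodge structures, and it multiplies the intersection form by a positive rational number.

Let $(x,y)$ be very general. Passing from $E_x\times E_y$ to the Kummer surface of a cover of degree $d$ multiplies the form by $2d$. So for a suitable $d$ a multiple of \eqref{T} is a Hodge isometry between the rational transcendental lattices of two K3 surfaces of Picard number $18$. For Picard number at least $11$ such isometries are algebraic by a theorem of Mukai \cite{Muk}. The cycle can be defined over a finite extension of $K_0(x,y)$. Since \eqref{T} is invariant under monodromy, the sum of its conjugates is still nonzero on two-forms.
\end{proof}

\subsection{Iterated modifications.}

\begin{prop}\label{tower}
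Let $V$ be a parabolic bundle over a field $K\supset K_0$, and let $x_0=z(V),x_1,\dots,x_k\in K$ be algebraically independent over $K_0$. Let $Y$ be a smooth projective model of the pull-back of $S$ by the rational map
$$z_k\colon\PP(V|_{x_1})\times\dots\times\PP(V|_{x_k})\dashrightarrow\PP^1$$
given by the value of $z$ on the simultaneous modification. Put $N=\bigotimes_{i=0}^kh^1(E_{x_i})$.

There is a morphism $\Gamma\colon N\to h(Y)$ over $K$ such that ${}^t\Gamma\circ\Gamma$ is a nonzero scalar in cohomology. Every morphism $N\to h(Y)$ is homologous to a multiple of $\Gamma$.
\end{prop}
\begin{proof}
Let $Y_i$ be the product of $E_{x_{i+1}}\times\dots\times E_{x_k}$ with the pull-back of $S$ by $z_i$. Thus $Y_0=\prod_{i=0}^kE_{x_i}$ and $Y_k$ is birational to $Y$. Both $Y_{i-1}$ and $Y_i$ are fibered over the product of the first $i-1$ lines. By Lemma \ref{hecke} their generic fibers are, up to a common factor, $E_{x_i}\times E_{z_{i-1}}$ and $Y_{x_i,z_{i-1}}$. Lemma \ref{k3} gives a correspondence between the generic fibers that is nonzero on relative top forms. Its closure is therefore injective on holomorphic top forms of the total spaces. By composition we get $\Gamma\colon N\to h(Y)$ which is nonzero on $H^{k+1,0}$.

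The curves $E_{x_i}$ are pairwise non-isogenous and have no complex multiplication. So the Hodge structure of $N$ is simple with endomorphism ring $\QQ$. Hence ${}^t\Gamma\circ\Gamma$ is a scalar in cohomology. It is nonzero because $\int_Y\Omega\wedge\overline\Omega\neq0$ for a nonzero holomorphic top form $\Omega$.

Modifications at different points commute, so $z_k$ has degree two in each variable. It is regular outside codimension two. A holomorphic top form on $Y$ thus gives a section of $K_{(\PP^1)^k}\otimes z_k^*\OO(1)=\OO$. So $h^{k+1,0}(Y)=1$, and the Hodge structure of $N$ occurs only once in $H^{k+1}(Y)$.
\end{proof}

Let $U\subset\PP^1\setminus\Sigma$ be a nonempty open set and $U^{(k)}$ its symmetric power. Let $\mathcal E\in\DM(U)$ be the relative $h^1$ of $S$, i.e.\ the part anti-invariant under inversion. For $\mathcal G\in\DM(U)$ and a character $\eps$ of $\mathfrak S_k$, denote by $\mathcal G^{[\eps]}\in\DM(U^{(k)})$ the $\eps$-isotypic part of the direct image of $\mathcal G^{\boxtimes k}$.

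\begin{cor}\label{descent}
Let $D$ be the generic point of $U^{(k)}$. Consider the following varieties over $\CC(U^{(k)})$:
\begin{enumerate}
\item the modifications along $D$ of $V=\OO^2$ with very general lines,
\item the general modifications along $D$ of the bundle of Lemma \ref{hecke}(2), modulo the action of $\Gm$ that rescales one summand.
\end{enumerate}
Let $Y$ be a smooth projective model of the pull-back of $S$ by $z$ to this variety. Then for some $\eps$ the motive $h(Y)$ has the direct summand $\mathcal E^{[\eps]}_D\otimes h^1(E_{z(V)})$ in case (1), and $\mathcal E^{[\eps]}_D$ in case (2).
\end{cor}
\begin{proof}
Over $\CC(U^k)$ we have $D=x_1+\dots+x_k$ and Proposition \ref{tower} applies. In case (2) we use $\Gm$ to fix the modification at $x_1$. By Lemma \ref{hecke}(2) the point $x_1$ then plays the role of $x_0$. The group $\mathfrak S_k$ acts by a character $\eps$ on the line spanned by the class of $\Gamma$. So the $\eps$-component of $\Gamma$ is homologous to $\Gamma$, and it descends together with its transpose. Their composition is invertible by Kimura's theorem.
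\end{proof}

Finally we extend the family $E_{z(V)}$ over $\mathcal P$. Take the closure in $\mathcal P\times S$ of the set of pairs $(V,e)$ with $e\in E_{z(V)}$, and let $\mathcal A$ be its resolution. It exists because resolution of singularities commutes with smooth morphisms (\cite[Theorem 3.36]{Kol}). For a variety $T\to\mathcal P$ we get a projective morphism $\mathcal A_T\to T$. We denote by $A\in\DM(T)$ the direct image of $\one$. The formation of $A$ commutes with base change. In particular $A$ is constant along any constant family of parabolic sheaves.

\section{Motives of fiber products}
For the threefolds of \cite{Schoen} the conjecture of Kimura and O'Sullivan reads as follows.

\begin{conj}\label{conj}
A smooth projective model of the fiber product of two rational elliptic surfaces with section has a finite-dimensional motive.
\end{conj}

We prove it when both surfaces $S_1$, $S_2$ are Beauville surfaces. We write $\Sigma_i$, $\mathcal E_i$, $\mathcal P_i$, $\mathcal A_i$, $A_i$ for the objects attached to $S_i$.

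\subsection{Products twisted by a quadratic character.}
Let $C\to\PP^1$ be a double cover whose branch set $B$ is nonempty and disjoint from $\Sigma_1\cup\Sigma_2$. Put
$$R=\Sigma_1\cup\Sigma_2\cup B,\qquad r=\sharp R,\qquad U=\PP^1\setminus R.$$
Let $\chi\in\DM(U)$ be the anti-invariant part of the cover. We fix a point $a\in B$, put $R'=R\setminus\{a\}$, and trivialize $\OO(1)$ at the points of $R$. If a divisor is given by a section $D$ of $\OO(k)$, then $\chi^{[1]}=\kappa(\prod_{b\in B}D(b))$.

Fix $k\geq5r^2$. Let $\eps_1$ be the character given by Corollary \ref{descent}(1) for $S_1$, and $\eps_2$ the one given by Corollary \ref{descent}(2) for $S_2$.

Let $Q$ be the smooth variety of subsheaves $V\subset\OO^2$ whose quotient has length $k$ and is supported in $U$. The support map $q\colon Q\to U^{(k)}$ is projective. Let $\widetilde Q$ be the variety of complete flags from $V$ to $\OO^2$. It maps to $U^k$ and to $Q$. The map $\widetilde Q\to Q$ is pulled back from the stack $\Coh_0$ of torsion sheaves by a smooth morphism. Over $\Coh_0$ the stack of flags is smooth and its projection is small (\cite{Lau}, see also \cite{FGV}). The fibers of $\widetilde Q\to Q$ are disjoint unions of products of Springer fibers, hence are paved by affine spaces (\cite{Spa}).

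It follows that the direct image of $\mathcal E_2^{\boxtimes k}$ on $Q$ is admissible. Over the reduced divisors it has the summand $q^*\mathcal E_2^{[\eps_2]}$. By Lemma \ref{spread}(1) this extends to a summand $\mathcal L\in\DM(Q)$, a motivic version of Laumon's sheaf. We equip $\OO^2$ with very general lines over $\Sigma_1$. This defines a map $Q\to\mathcal P_1$.

\begin{lem}\label{stepA}
If $\RG(Q,A_1\otimes\mathcal L\otimes\chi^{[1]})=0$, then the $\eps_1\eps_2$-isotypic part of $\RG(U,\mathcal E_1\otimes\mathcal E_2\otimes\chi)^{\otimes k}$ is zero. If $\RG(Q,A_1\otimes\chi^{[1]})=0$, then the $\eps_1$-isotypic part of $\RG(U,\mathcal E_1\otimes\chi)^{\otimes k}$ is zero.
\end{lem}
\begin{proof}
Let the four lines vary in $(\PP^1)^4$. The map $(\PP^1)^4\to\mathcal P_1$ is smooth because $\OO^2$ is rigid. The stacks of inclusions $V\subset V_0$ with quotient supported in $U$, with or without a flag, are smooth over $\mathcal P_1$ by both projections. So $\widetilde Q\times(\PP^1)^4$ and $Q\times(\PP^1)^4$ are smooth over $\mathcal P_1$. By generic smoothness the pull-backs of $\mathcal A_1$ to $\widetilde Q$ and to $Q$ are smooth for general lines.

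Hence $q_*(A_1\otimes\mathcal L)$ is pure. By Corollary \ref{descent}(1) and Lemma \ref{spread}(2) it contains the admissible object
$$(\mathcal E_1\otimes\mathcal E_2)^{[\eps_1\eps_2]}\otimes h^1(E)$$
as a direct summand, where $E$ is a fixed smooth fiber of $S_1$. We tensor with $\chi^{[1]}$ and apply $\RG$. The first claim follows from the K\"unneth formula, since $\one$ is a summand of $h^1(E)\otimes h^1(E)^\vee$. The second is proved in the same way from $q_*A_1$.
\end{proof}

We stratify $Q$ by the smooth subvarieties $Q_j$ on which
$$V\simeq\OO(-j)\oplus\OO(-n),\qquad 0\leq j\leq n,\quad j+n=k.$$
Let $H_j$ be the variety of pairs $(v,w)\in H^0(\OO(j)^2)\times H^0(\OO(n)^2)$ such that $D=\det(v,w)$ has no zero in $R$. It is a torsor over $Q_j$ under the automorphism group of $V$.

Put $L=\Omega^1(-n)$. By Serre duality a linear form $\eta$ on $H^0(\OO(n)^2)$ defines an extension
$$0\to L\to W_\eta\to\OO^2\to0.$$
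Consider the variety
$$I=\{(v,w,[\eta]):\ (v,w)\in H_j,\quad \eta\bigl(v\cdot H^0(\OO(n-j))\bigr)=0,\quad \eta(w)=0\}.$$
It is a $\PP^{k-1}$-bundle over $H_j$. The two conditions on $\eta$ say that $v$ and $w$ lift to $W_\eta$, and the lifts $\tilde v,\tilde w$ are unique. The sheaf $W_\eta/\tilde v\,\OO(-j)$, with the lines given by $L$ over $\Sigma_2$, defines a map $I\to\mathcal P_2$.

\begin{lem}\label{stepB}
The pull-back of $\mathcal L$ to $H_j$ is a direct summand of the direct image of $A_2$ by $I\to H_j$.
\end{lem}
\begin{proof}
Put $\mathcal F=\OO^2/v\,\OO(-j)$. The map $v\mapsto\mathcal F$ to the stack of coherent sheaves of rank one is smooth, since $H^1(\OO)=\Ext^1(\OO^2,\mathcal F)=0$. Moreover $H^0(\OO(n)^2)\to H^0(\mathcal F(n))$ is surjective and $H^1(\mathcal F(n))=0$. So $H_j$ is smooth over the stack of injections $\OO(-n)\to\mathcal F$, which is a vector bundle over $\Coh_0$. Thus $H_j\to\Coh_0$ is smooth, and the pull-back of $\mathcal L$ is admissible.

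Next we show that $I\to\mathcal P_2$ is smooth. The forms $\eta$ satisfying the first condition are the elements of $\Ext^1(\mathcal F,L)$. By base change, the variety of pairs $(v,\eta)$ is smooth over the stack of injections $L\to V'$, where $V'=W_\eta/\tilde v\,\OO(-j)$. Let $V''\subset V'$ be the sheaf of sections with values in the parabolic lines. The stack of injections is smooth over $\mathcal P_2$ wherever $\Ext^1(L,V'')=0$. This vanishing holds because $V''$ is an extension of $\mathcal F(-\Sigma_2)$ by $L$ and $H^1(\mathcal F(n-2))=0$. Finally $w$ ranges over an open subset of the vector bundle $\ker\eta$. So $I\to\mathcal P_2$ is smooth, and the direct image of $A_2$ is pure.

Over the generic point of $H_j$ the divisor $D=\sum x_i$ is reduced. The points of the fiber of $I$ are the forms
$$\eta(\delta)=\sum c_i\det(v(x_i),\delta(x_i)),\qquad (c_1:\dots:c_k)\in\PP^{k-1}.$$
The sheaf $V'$ contains $L\oplus\tilde w\,\OO(-n)$ with quotient $\OO_D$. Thus $V'(-D)$ is a modification along $D$ of $L\oplus\OO(-n)\simeq L\otimes(\OO\oplus\OO(2))$, and $c_i$ is the slope of the modifying line at $x_i$ in suitable bases. So the generic fiber of $I$ is birational to the base change of the variety in Corollary \ref{descent}(2). We conclude by that corollary and Lemma \ref{spread}(2).
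\end{proof}

The following lemma uses nothing about $A_2$ except that it comes from $\mathcal P_2$. It holds over any algebraically closed extension of $\CC$.

\begin{lem}\label{stepC}
Let $I^\circ\subset I$ be the subvariety on which $v$ and $w$ take prescribed values $v_s,w_s$ at all $s\in R'$. Then $\RG(I^\circ,A_2\otimes\kappa(D(a)))=0$.
\end{lem}
\begin{proof}
We first fix $(v,[\eta])$. Then $A_2$ is constant and $w$ ranges over the subset $D(a)\neq0$ of an affine space, possibly empty. If the affine function $D(a)=\det(v(a),w(a))$ is not constant on this space, the fiber contributes zero by \eqref{kummer}.

So we may restrict to the locally closed set where $\eta$, on the sections $\delta$ vanishing along $R'$, is a nonzero multiple of $\det(v(a),\delta(a))$. There
$$\eta(\delta)=\sum_{s\in R}\lambda_s(\delta(s)),\qquad \lambda_a=c\det(v(a),\cdot),\quad c\neq0,$$
for unique linear forms $\lambda_s$ on $\CC^2$. The equation $\eta(w)=0$ reads $cD(a)=-\sum_{s\in R'}\lambda_s(w_s)$. We normalize $\eta$ so that both sides equal $1$. Then $w$ ranges over an affine bundle on which $D(a)=1/c$, and we can forget $w$.

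We now fix the $\lambda_s$ for $s\in R'$. Since $\lambda_a(v(a))=0$, the condition that $v$ lifts involves only the fixed data. It remains to prove that $\RG(A_2\otimes\kappa(c))$ vanishes on the variety of pairs $(v,c)$, where $c\in\Gm$, $v(a)\neq0$, and $v$ takes the prescribed values on $R'$.

We have explicitly
$$W_\eta=\{(y,m)\in\OO^2\oplus L(R):\ \res_sm=\lambda_s(y(s))\text{ for }s\in R\},\qquad\tilde v=(v,u).$$
Here $u$ is the unique section of $\Omega^1(R)(j-n)$ with residues $\lambda_s(v_s)$ on $R'$ and $0$ at $a$. It does not depend on $(v,c)$. We distinguish two cases.

\emph{The case $u=0$.} Fix $v$. As $n\geq2r$, there is a map $\phi\colon L(R)\to\OO^2$ that vanishes on $R'$ and satisfies $\det(v(a),\phi(m)(a))=\res_am$. The automorphism
$$(y,m)\mapsto(y+(c^{-1}-1)\phi(m),m)$$
takes the sheaf $W_\eta$ with parameter $1$ to the one with parameter $c$. It fixes $\tilde v=(v,0)$. It also preserves the lines, because near $s\in\Sigma_2$ we have $\phi(L)\subset\OO^2(-2s)\subset W_\eta(-s)$. So the family of parabolic sheaves is constant in $c$, and \eqref{kummer} applies.

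\emph{The case $u\neq0$.} Now $n-j\leq r-2$, so $j\geq2r^2$. Moreover $u$ has at most $r-2$ zeros counted with multiplicity, and $a$ is one of them. Let $Z$ be the union of $R$ and these zeros. This time we fix $\lambda_a$, and hence $W=W_\eta$. Then $v(a)$ is a nonzero vector of $\ker\lambda_a$, and it determines $c$.

Put $W^+=W\cap\OO^2$. As $\lambda_a\neq0$, near $a$ the sheaf $W$ is the direct sum of $W^+$ and the graph of a local map $\phi_0\colon L(R)\to\OO^2$. Choose a linear map $\theta$ which extends a section of $\OO(j)^2$ over the divisor $ra$ to a global section vanishing to order $r$ at the other points of $Z$. The formula
$$v_\tau=v+(\tau-1)\,\theta(v-\phi_0u),\qquad\tau\in\Gm,$$
defines an action of $\Gm$. It preserves the values on $R'$. Since $u(a)=0$, it multiplies $v(a)$ by $\tau$ and $c$ by $\tau^{-1}$. Our variety is thus the product of $\Gm$ with the subvariety $c=1$. By \eqref{kummer} it is enough to show that the family of parabolic sheaves $W/(v_\tau,u)$ is constant on each orbit.

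Outside $Z$ each of these sheaves is identified with $W^+$. So it suffices to give isomorphisms near the points of $Z$ that are the identity on $W^+$, for they glue automatically. Near $p\in Z\setminus\{a\}$ we have $v_\tau-v=\phi(u)$, where $\phi\colon L(R)\to\OO^2$ is a local map vanishing to order two at $p$. The automorphism $(y,m)\mapsto(y+\phi(m),m)$ of $W$ takes $(v,u)$ to $(v_\tau,u)$. It is the identity on $W^+$ and on $W|_p$, so it preserves the line if $p\in\Sigma_2$.

Near $a$ we first apply the automorphism equal to $1$ on $W^+$ and to $\tau^{-1}$ on the graph of $\phi_0$. It takes $(v,u)$ to
$$\tau^{-1}\bigl(\tau(v-\phi_0u)+\phi_0u,\ u\bigr).$$
The first entry in the bracket agrees with $v_\tau$ to order $r$, and we correct the difference as before. All these isomorphisms are regular in $\tau$, which ends the proof.
\end{proof}

\begin{prop}\label{vanishing}
For $k\geq5r^2$ we have
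$$\Sym^k\RG(U,\mathcal E_1\otimes\mathcal E_2\otimes\chi)=0,\qquad\Lambda^k\RG(U,\mathcal E_1\otimes\chi)=0.$$
\end{prop}
\begin{proof}
On $H_j$ the motives $A_1$ and $\kappa(D(b))$ for $b\neq a$ are pulled back from the variety of values of $(v,w)$ on $R'$. By Lemmas \ref{stepB} and \ref{stepC} we get $\RG(H_j,A_1\otimes\mathcal L\otimes\chi^{[1]})=0$. Fixing $v$ and the values of $w$ on $R'$, we get $\RG(H_j,A_1\otimes\chi^{[1]})=0$ directly from \eqref{kummer}.

The map $H_j\to Q_j$ is a composition of affine bundles, $\Gm$-torsors and possibly a $\PP^1$-bundle. The vanishing of $\RG$ descends along each of these. For a $\Gm$-torsor, vanishing upstairs means that the first Chern class acts invertibly downstairs, whereas this class is nilpotent. So both hypotheses of Lemma \ref{stepA} hold.

Thus for each of our two motives either $\Sym^k$ or $\Lambda^k$ is zero. Since $\chi$ is ramified at $a$ and $U$ has negative Euler characteristic, their realizations are nonzero and concentrated in degree $3$ and $2$ respectively. This excludes $\Lambda^k$ for the first and $\Sym^k$ for the second.
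\end{proof}

\subsection{Removing the twist.}
Proposition \ref{vanishing} concerns open varieties. We need two lemmas to pass to their compactifications. In both, $e_k$ is either the symmetrizer or the antisymmetrizer in $\QQ[\mathfrak S_k]$.

\begin{lem}\label{formal}
Let $\gamma\colon N'\to M$ and $\rho\colon M\to N$ be morphisms of a $\QQ$-linear tensor category with $\rho\gamma=0$. Assume that on $M^{\otimes k}$ we have
$$e_k=\alpha\circ(\rho\otimes1)\circ e_k=e_k\circ(\gamma\otimes1)\circ\beta$$
for some $\alpha$ and $\beta$. Then $e_{2k-1}=0$ on $M^{\otimes(2k-1)}$.
\end{lem}
\begin{proof}
Put $m=2k-1$. We apply each hypothesis $k$ times, always to $k$ factors that are still equal to $M$. This gives
$$e_m=\alpha'\circ(\rho^{\otimes k}\otimes1)\circ e_m\circ(\gamma^{\otimes k}\otimes1)\circ\beta'.$$
As $2k>m$, every permutation in the middle joins some $\gamma$ to some $\rho$.
\end{proof}

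Let $\mathcal B$ be the class of finite direct sums of motives $\LL^i$ and $h^1(E)\otimes\LL^i$, where $E$ runs through elliptic curves. Modulo algebraic equivalence every nonzero morphism between two of these generators is invertible. By the \emph{Gysin map} of a divisor we mean that of its resolution.

\begin{lem}\label{criterion}
Let $X$ be smooth and projective, let $M=(X,\pi)$ with ${}^t\pi=\pi$, and let $Z,Z'\subset X$ be divisors, possibly empty. Assume that
\begin{enumerate}
\item the cycle $e_k\circ\pi^{\otimes k}$ is zero in $\CH^*((X\setminus Z)^k\times(X\setminus Z')^k)$,
\item the Gysin map from $Z$ to $M$ factors through a map $\gamma\colon N\to M$ with $N\in\mathcal B$,
\item the Gysin map from $Z'$ to $M$ factors through a map $\gamma'\colon N'\to M$ with $N'\in\mathcal B$ and ${}^t\gamma'\circ\gamma'$ invertible.
\end{enumerate}
Then $M$ is finite-dimensional.
\end{lem}
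\begin{proof}
Algebraically trivial self-correspondences are nilpotent (\cite{Voe,Voi}). So projectors lift, an algebraically trivial projector is zero, and we may work modulo algebraic equivalence.

By (3) we have $M=N'\oplus\ker{}^t\gamma'$. Split off from the second summand as many objects of $\mathcal B$ as possible. The process stops since each step lowers the total Betti number. Let $M_0$ be what remains, with inclusion $i$ and projection $p$. Then $p\gamma'=0$ and ${}^t\gamma'\, i=0$. The composition $({}^t\gamma\, i)(p\gamma)$ is also zero, for otherwise $M_0$ would have a summand in $\mathcal B$.

By (1) and the localization sequence, $e_k$ is a sum of endomorphisms of $M^{\otimes k}$ of two kinds. Those of the first kind begin with ${}^t\gamma$ on one factor. Those of the second kind end with $\gamma'$ on one factor, and they are killed by $p^{\otimes k}$. Composing with $e_k$ we get $e_k=\alpha\circ({}^t\gamma\,i\otimes1)\circ e_k$ on $M_0^{\otimes k}$. The transposed relation gives $e_k=e_k\circ(p\gamma\otimes1)\circ\beta$. By Lemma \ref{formal} the motive $M_0$ is finite-dimensional, and hence so is $M$.
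\end{proof}

\begin{thm}\label{main}
Let $S_1\to\PP^1$ and $S_2\to\PP^1$ be Beauville surfaces. Let $C\to\PP^1$ be one of the following:
\begin{itemize}
\item the identity,
\item a double cover branched away from the singular fibers of $S_1$ and $S_2$.
\end{itemize}
Then every smooth projective threefold rationally dominated by $S_1\times_{\PP^1}S_2\times_{\PP^1}C$ has a finite-dimensional Chow motive.
\end{thm}
\begin{proof}
A rational map of threefolds is resolved by blowing up points and smooth curves. So finite-dimensionality descends along dominant rational maps of threefolds. Hence we may choose the birational model freely, and we may replace $S_1$ and $S_2$ by isogenous surfaces.

Let $X$ be the blow-up of the nodes of $S_1\times_{\PP^1}S_2$, and put $X_C=X\times_{\PP^1}C$. The inversions $\iota_1,\iota_2$ and the covering involution $\iota_3$ act on these smooth threefolds. Put
$$\pi=\tfrac14(1-\iota_1)(1-\iota_2),\qquad\pi_C=\tfrac12(1-\iota_3)\pi.$$
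The normalized components of the singular fibers are smooth rational surfaces or products $\PP^1\times E$ with $E$ elliptic. Their motives lie in $\mathcal B$.

\emph{The twisted part.} Let $C$ be a double cover. The part of $\RG(X_C|_U,\one)$ cut out by $\pi_C$ is $\RG(U,\mathcal E_1\otimes\mathcal E_2\otimes\chi)$. By Proposition \ref{vanishing} the natural map from its $k$-th symmetric power to $h(X_C^k)$ is zero. This means that
\begin{equation}\label{relation}
e_k\circ\pi_C^{\otimes k}=0\quad\text{in }\CH^*\bigl((X_C|_U)^k\times X_C^k\bigr).
\end{equation}
The fibers over $B$ are fixed pointwise by $\iota_3$, so $\pi_C$ kills their Gysin maps. By Lemma \ref{criterion} with $Z'=\emptyset$ the motive $(X_C,\pi_C)$ is finite-dimensional.

\emph{The parts invariant under an inversion.} The same argument, with the second assertion of Proposition \ref{vanishing}, applies to the part of $h(S_i\times_{\PP^1}C)$ on which $\iota_i=\iota_3=-1$. The rest of this motive comes from the quotients by $\iota_3$ and $\iota_i$, which are rational and ruled respectively. So $S_i\times_{\PP^1}C$ has a finite-dimensional motive. This is clear also for $C=\PP^1$.

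Blow up the components of codimension at least two of the fixed locus of $\iota_1$ on $X_C$. The quotient by $\iota_1$ is then smooth and birational to $\PP^1\times(S_2\times_{\PP^1}C)$. Hence the $\iota_1$-invariant part of $h(X_C)$ is finite-dimensional, and similarly for $\iota_2$. It remains to treat $M=(X,\pi)$.

\emph{The choice of a fiber.} If $\Sigma_1\neq\Sigma_2$, we choose $s\in\Sigma_1\setminus\Sigma_2$. Suppose that $\Sigma_1=\Sigma_2$. Let $\mathbb V$ be the direct image on $\PP^1$ of the tensor product of the two local systems $H^1$. Its Euler characteristic is $2\cdot4-4\cdot2=0$. The holomorphic three-form on $X$ shows that $H^1(\mathbb V)\neq0$, so by duality $H^0(\mathbb V)\neq0$. Thus the two local systems are isomorphic and the surfaces are isogenous. In this case we take $S_2=S_1$ and any $s\in\Sigma_1$.

By \cite[Lemma 2.2]{Kap} a Beauville surface is isogenous to one with a fiber of type $I_1$ over any prescribed point of $\Sigma$. So in both cases we may assume that the fiber $\Theta$ of $S_1$ over $s$ is of type $I_1$.

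\emph{Specialization.} Choose a coordinate with $s=\infty$ and consider the double covers $y^2=1-\tau t^2$. Over $t\neq\infty$ they form a smooth family near $\tau=0$, whose special member is the trivial cover. The relation \eqref{relation} holds over the algebraic closure of $\CC(\tau)$ by the Lefschetz principle, and hence over $\CC(\tau)$. We restrict it to $t\neq\infty$ and specialize to $\tau=0$ (\cite[\S20.3]{Ful}). The cycle is a combination of graphs of automorphisms of the family. On the component where $y=1$ in all factors we therefore obtain
$$e_k\circ\pi^{\otimes k}=0\quad\text{in }\CH^*\bigl((X\setminus Z)^k\times(X\setminus X_s)^k\bigr),$$
where $Z$ is the union of the singular fibers. It is now enough to check condition (3) of Lemma \ref{criterion} for $Z'=X_s$.

If $s\notin\Sigma_2$, the normalization of $X_s$ is $\PP^1\times E$. The involution $\iota_1$ acts trivially on its motive, so we can take $N'=0$.

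If $S_1=S_2$, the normalization of $X_s$ consists of the exceptional quadric and of $\PP^1\times\PP^1$ blown up in four points. Its motive is a sum of powers of $\LL$. The classes of the points, of the two components, and of the curves $\Theta\times0$ and $0\times\Theta$ are invariant under $\iota_1$, so $\pi$ kills them. The remaining generators map to the rulings $\ell,\ell'$ of the quadric. Near the node the fiber product has the equation $x_1y_1=x_2y_2$, and $\iota_i$ exchanges $x_i$ with $y_i$. So each $\iota_i$ exchanges the rulings, and only the class $\ell-\ell'$ survives. The strict transform $\Delta_S$ of the diagonal meets the quadric transversally in a line, so $\Delta_S\cdot(\ell-\ell')=\pm1$. We take $N'=\LL\oplus\LL^2$, mapped to $M$ by $\pi_*\Delta_S$ and $\ell-\ell'$.
\end{proof}

\subsection{Calabi--Yau threefolds.}
For $\sigma\in\mathrm{PGL}_2(\CC)$ put $X_\sigma=S_1\times_{\PP^1}\sigma^*S_2$. For general $\sigma$ this is a smooth Calabi--Yau threefold (\cite{Schoen}). Deligne's criterion from \cite[\S7]{Del} shows that it cannot be reached from curves.

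\begin{cor}
For very general $\sigma$ the motive of $X_\sigma$ is finite-dimensional and is not of abelian type.
\end{cor}
\begin{proof}
Being of abelian type also descends along dominant rational maps of threefolds. So we may assume that both surfaces have a fiber of type $I_1$. Choose a disc $\sigma_\tau$ along which these two fibers cross transversally at $\tau=0$ and no other singular fibers meet. The threefolds acquire one node $x_1y_1-x_2y_2=\tau$. The period of the holomorphic form over the vanishing cycle $\delta$ is $c\tau+O(\tau^2)$ with $c\neq0$. So for small $\tau\neq0$ the logarithm of the monodromy $\pm\langle\cdot,\delta\rangle\delta$ has a nonzero component $H^{3,0}\to H^{0,3}$.

At a very general point this logarithm lies in the Lie algebra of the Mumford--Tate group. That Lie algebra therefore has a component of type $(-3,3)$. For a motive of abelian type only the types $(-1,1)$, $(0,0)$ and $(1,-1)$ can occur.
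\end{proof}

Theorem \ref{main} applies to the rigid self-products of \cite{Schoen}, to the rigid twisted products of \cite{Schuett}, and to the fiberwise Kummer quotients of products of two Beauville surfaces. For a rigid Calabi--Yau threefold $Y$ the even cohomology is algebraic. So $h(Y)$ is the orthogonal sum of powers of $\LL$ and of a motive $t(Y)$ whose cohomology is $H^3(Y)$.

\begin{cor}
Let $Y$ and $Y'$ be rigid projective Calabi--Yau threefolds, each dominated by a fiber product of two Beauville surfaces.
\begin{enumerate}
\item We have $\Sym^2t(Y)\simeq\LL^3$ and $\Sym^3t(Y)=0$.
\item Every correspondence in $\CH^3(Y\times Y')$ that is nonzero on $H^{3,0}$ induces isomorphisms
$$t(Y)\simeq t(Y'),\qquad\CH^*(Y)_{\mathrm{hom}}\simeq\CH^*(Y')_{\mathrm{hom}}.$$
\end{enumerate}
\end{cor}
\begin{proof}
The intersection pairing splits off $\LL^3$ from $\Sym^2t(Y)$. The complement and $\Sym^3t(Y)$ are finite-dimensional and have no cohomology, so they are zero.

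Let $\Gamma\colon t(Y)\to t(Y')$ be induced by a correspondence as in (2). In cohomology it is an invertible map between symplectic planes. So ${}^t\Gamma\circ\Gamma$ and $\Gamma\circ{}^t\Gamma$ are nonzero scalars in cohomology, and they are invertible by Kimura's theorem. Finally $\CH^*(t(Y))=\CH^*(Y)_{\mathrm{hom}}$.
\end{proof}

\begin{rem}
We have not proved Conjecture \ref{conj} for surfaces with five or more singular fibers, nor do we construct the correspondences that the Tate conjecture predicts over $\QQ$. The proof of Lemma \ref{stepC} does not depend on the number of singular fibers. The main missing ingredient for other surfaces is a substitute for the cycles of Lemma \ref{k3}.
\end{rem}

\end{document}
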